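# The focusing nonlinear Schrödinger equation in a fixed neighborhood of the gradient catastrophe point

Claude

*Autonomous unpublished manuscript*

### Uniform $O(\varepsilon)$ asymptotics and the position, height and shape of every spike

**Abstract.** Bertola and Tovbis described the semiclassical limit of the focusing nonlinear Schrödinger (NLS) equation within distance $O(\varepsilon^{4/5})$ of a point of gradient catastrophe. Their errors are $O(\varepsilon^{3/5})$ between the spikes and $O(\varepsilon^{1/5})$ on them. We treat a neighborhood $D$ that does not depend on $\varepsilon$ and prove that: i) throughout $D$ the *tritronquée* solution of Painlevé I determines the NLS solution with uniform error $O(\varepsilon)$; ii) all the spikes in $D$ correspond one to one to poles of the *tritronquée*, which locate them to within $O(\varepsilon^2)$ and give their heights to within $O(\varepsilon)$; iii) the height of the first spikes differs from three times the background by an explicit term of order $\varepsilon^{4/5}$; iv) the formula of Dubrovin, Grava and Klein holds with its conjectured remainder $O(\varepsilon^{4/5})$. The results also cover the exact Cauchy data $\operatorname{sech}x\,e^{-i\mu\ln\cosh x/\varepsilon}$, $\mu\ge2$.

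## 1 Introduction and main results

Our subject is the limit $\varepsilon\to0$ of
$$i\varepsilon q_t+\varepsilon^2q_{xx}+2|q|^2q=0.\tag{1-1}$$
For suitable analytic data, $q$ begins as a modulated plane wave (genus zero). Beyond a breaking curve it becomes a modulated two-phase wave (genus two) [KMM, TVZ1]. For the radiative data of [TVZ1, TVZ3], the error of these approximations is $O(\varepsilon)$ on compact subsets of either region. The two branches of the breaking curve meet at the **point of gradient catastrophe** $(x_0,t_0)$.

### 1.1 The breaking curve and its tip

Thin strips along the breaking curve, with the tip removed, were treated in [BT1] with error $O(\varepsilon^{1/2})$. Dubrovin, Grava and Klein [DGK] conjectured that the tip is governed by the *tritronquée* solution of
$$y''=6y^2-v,\tag{1-2}$$
with a remainder $O(\varepsilon^{4/5})$. Bertola and Tovbis [BT] obtained this description with remainder $O(\varepsilon^{3/5})$ and left the sharper estimate open. They also discovered that each pole of $y$ produces a spike, which up to $O(\varepsilon^{1/5})$ is a Peregrine breather of three times the background height.

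Since then, the poles have been confined to a sector [CHT], and a sine-Gordon analogue of [BT] has been proved [LM]. A different, nongeneric focusing regime is studied in [BJM].

The analysis of [BT] and [LM] keeps $v$ bounded. It therefore covers a region of size $\varepsilon^{4/5}$ and finitely many spikes, and it does not reach the regions where the genus zero and genus two formulas are proved. *The **main goal** of this paper is to close that gap, with the same accuracy $O(\varepsilon)$ as in those regions.*

### 1.2 Description of results

Let $\alpha=a+ib$ be the branch-point at the catastrophe, so that $b$ is the background amplitude. Put
$$\Delta x=x-x_0,\qquad \Delta t=t-t_0,\qquad s=\Delta x+2(\alpha+a)\Delta t .$$
Let $y$ be the *tritronquée* and $H=\frac12y'^2+vy-2y^3$, so that $H'=y$. At a pole $v_p$ we have $H=-(v-v_p)^{-1}+H_p+o(1)$. We use the scaled quantities
$$\nu=\varepsilon^{4/5}v,\quad U=\varepsilon^{2/5}y(v),\quad P=\varepsilon^{3/5}y'(v),\quad E=\varepsilon^{6/5}H(v),\quad \nu_p=\varepsilon^{4/5}v_p,\quad E_p=\varepsilon^{6/5}H_p.\tag{1-3}$$

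From the scattering data we construct the following objects, **none of which depends on $\varepsilon$**:

- real-analytic functions $\mathcal X(\nu,E)\in\mathbb R^2$ and $\Phi(\nu,E)\in\mathbb R$;
- three branch-points $\alpha_j(\nu,E)$ near $\alpha$;
- two real-analytic families $Q^{\rm reg}$, $Q^{\rm pole}$ of two-phase solutions of (1-1) with $\varepsilon=1$ and these branch-points.

For the data specified in Section 2 there is a fixed neighborhood $D$ of $(x_0,t_0)$ in which the following hold for all small $\varepsilon$.

1. (Proposition 4.1) There is a nonlinear coordinate $v(x,t,\varepsilon)$ on $D$, with $|v|$ ranging up to order $\varepsilon^{-4/5}$. It sends $(x_p,t_p)=\mathcal X(\nu_p,E_p)$ to $v_p$.

2. (Theorem 5.2) Outside disks of radius $O(\varepsilon)$ about the points $(x_p,t_p)$,
$$q(x,t,\varepsilon)=e^{i\Phi(\nu,E)/\varepsilon}\,Q^{\rm reg}(0,0;U,P,\nu)+O(\varepsilon).$$
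This one formula serves in both genus regions and across both breaking curves.

3. (Theorem 6.1) Inside these disks,
$$q(x_p+\varepsilon X,t_p+\varepsilon T,\varepsilon)=e^{i\Phi(\nu_p,E_p)/\varepsilon}\,Q^{\rm pole}(X,T;\nu_p,E_p)+O(\varepsilon).$$
The Peregrine approximation holds with error $O(\varepsilon^{4/5}+|s_p|)$, where $s_p=s(x_p,t_p)$.

4. (Theorem 6.1) The local maxima of $|q|$ above $2b$ **correspond one to one to poles**. Each lies within $O(\varepsilon^2)$ of $(x_p,t_p)$ and has height $\sum_j\operatorname{Im}\alpha_j(\nu_p,E_p)+O(\varepsilon)$. The first correction to $3b$ is given in (6-3).

5. (Corollary 5.1) On the scale $\varepsilon^{4/5}$ and away from the poles, the formula of [DGK] holds with remainder $O(\varepsilon^{4/5})$.

All error terms are uniform in $D$ and in $p$. The results concern solitonless data and nondegenerate catastrophes. They include the exact initial value problem of Example 2.1, which in [TVZ1, BT] is replaced by a problem with approximate scattering data.

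The proof is a nonlinear steepest descent analysis with three changes to the scheme of [BT].

- The $g$-function is deformed until it agrees *exactly* with the action of the Painlevé spectral curve.
- The whole leading WKB term of the Painlevé linear system is placed in the model problem. The next term is $O(\varepsilon)$, however large $v$ is.
- Positivity of the jump on the real axis replaces the local parametrices there.

Matching spectral curves by a change of variables goes back, at the formal level, to Kawai and Takei [KT]. Modified $g$-functions at a Painlevé I point were used in [DK]. That the maximal amplitude of an exact finite-gap solution is $\sum\operatorname{Im}\alpha_j$ is due to Wright [Wr] and Bertola and Tovbis [BT2]. For the Peregrine limit of two-phase solutions see [BG].

## 2 The inverse scattering problem and the catastrophe point

We use the conventions of [BT]. The $\sigma_j$ are the Pauli matrices, $^*$ is the conjugate transpose, and $c$ denotes positive constants independent of $\varepsilon$.

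**Problem 2.1.** Given $r_0(z,\varepsilon)$, put $r=r_0e^{2i(xz+2tz^2)/\varepsilon}$. Find $\Gamma$ holomorphic in $\mathbb C\setminus\mathbb R$ with
$$\Gamma_+=\Gamma_-\begin{pmatrix}1&\bar r\\0&1\end{pmatrix}\begin{pmatrix}1&0\\r&1\end{pmatrix}\ \text{ on }\mathbb R,\qquad \Gamma=\mathbf 1+\frac{\Gamma_1}{z}+o(z^{-1})\ \text{ as }z\to\infty .$$

The solution of this Riemann–Hilbert problem (RHP) satisfies $\Gamma(z)\Gamma(\bar z)^*=\mathbf 1$, and $q=-2(\Gamma_1)_{12}$ solves (1-1). A constant unimodular factor in $r_0$ only changes $q$ by a constant phase, and we disregard such factors.

Call a function $d(z,\varepsilon)$ on $\mathbb R$ **negligible** if, for every $n$, $(1+|z|)^nd$ is $O(1)$ in $L^\infty$ and $O(\varepsilon)$ in $L^1$.

**Definition 2.1.** We consider the reflection coefficients for which there are $\mu_-<\mu_+$ and functions $f_0(z)$, $\log S(z,\varepsilon)$, holomorphic in $\mathbb C_+$ and continuous up to $\mathbb R$, with the following properties.

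(a) On $\mathbb R$, $\operatorname{Im}f_0=\operatorname{sign}(\mu_+-z)\,w(z)$. Here $w>0$ on $(\mu_-,\mu_+)$, $w<0$ outside $[\mu_-,\mu_+]$, and $|w|\ge c|z-\mu_\pm|$ near $\mu_\pm$.

(b) $\log S$ is bounded uniformly in $\varepsilon$. For every large $\Lambda$, it is $O(\varepsilon)$ on $|z|=\Lambda$, and $1_{[-\Lambda,\Lambda]}\log|S|$ is negligible.

(c) $r_0-1_{[\mu_-,\mu_+]}\,Se^{-2if_0/\varepsilon}$ is negligible.

The admissible coefficients of [BT, TVZ3] satisfy this with $S=1$, provided their exponential decay at infinity is uniform in $\varepsilon$, that is, enters their bound on $r_0$ as a factor $e^{-c|z|}$.

### 2.1 The $g$-function

Write $f(z;x,t)=f_0(z)-xz-2tz^2$.

**Definition 2.2.** The point $(x_0,t_0)$ is a **generic gradient catastrophe** if there are $\alpha\in\mathbb C_+$, an arc $\gamma_m$ oriented from $\mu_+$ to $\alpha$, and a function $g_0$ with the following properties.

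(a) $g_0$ is bounded, Schwarz symmetric and holomorphic in $\overline{\mathbb C}\setminus(\gamma_m\cup\bar\gamma_m)$. The function $h_0=2g_0-f(\cdot\,;x_0,t_0)$ satisfies $h_{0+}+h_{0-}=0$ on $\gamma_m$.

(b) Near $\alpha$ we have $ih_0=\frac45\zeta_0^{5/2}$ (principal branch). Here $\zeta_0$ is a conformal coordinate that vanishes at $\alpha$ and maps $\gamma_m$ into $\mathbb R_-$.

(c) Three arcs $\gamma_c,\gamma_l,\gamma_r$ leave $\alpha$ along $\arg\zeta_0=\frac{2\pi}5,\frac{4\pi}5,-\frac{4\pi}5$ and end at $\mu_c<\mu_-$, $\mu_l\in(\mu_-,\mu_+)$, $\mu_r>\mu_+$. The four arcs meet only at $\alpha$. Away from $\alpha$, $\operatorname{Im}h_0>0$ on $\gamma_c$ and $\operatorname{Im}h_0<0$ on $\gamma_l\cup\gamma_r$.

**Remark 2.1.** These are the genericity and sign conditions of [BT], except that there the lenses $\gamma_l,\gamma_r$ end at $\mu_+$. Their ends can be moved apart. Indeed, the function equal to $\operatorname{Im}h_0$ on the right of $\gamma_m$ and to $-\operatorname{Im}h_0$ on the left is harmonic near $\mu_+$, with boundary values $w$. For their data $w'<0$ near $\mu_+$, so this function decreases with $\operatorname{Re}z$ in a half-disk about $\mu_+$.

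Let $R=\sqrt{(z-\alpha)(z-\bar\alpha)}\sim z$, with cut $\gamma_m\cup\bar\gamma_m$. The function $\omega=\zeta_0^{1/2}/(iR)$ is holomorphic and nonzero at $\alpha$. Define the constants $C,\omega_0,d_0,d_1$ by
$$C=\zeta_0'(\alpha),\qquad\omega_0=\omega(\alpha),\qquad h_0'=R^3\big(d_0+d_1(z-\alpha)+\cdots\big).\tag{2-1}$$
Then $\omega_0^2=iC/(2b)$ and $d_0\neq0$.

The arcs divide $\mathbb C_+$ into four regions. Set
$$K=\begin{pmatrix}1&0\\-j_1&1\end{pmatrix}\begin{pmatrix}1&j_2\\0&1\end{pmatrix},\tag{2-2}$$
where $(j_1,j_2)$ equals $(1,0)$ between $\gamma_c$ and $\gamma_l$, $(1,1)$ between $\gamma_l$ and $\gamma_m$, $(0,-1)$ between $\gamma_m$ and $\gamma_r$, and $(0,0)$ elsewhere. On $\gamma_m$ we have $K_+=K_-\,i\sigma_2$.

**Example 2.1.** For $\mu\ge2$, the exact solution of (1-1) with
$$q(x,0,\varepsilon)=\operatorname{sech}x\;e^{-i\mu\ln\cosh x/\varepsilon}\tag{2-3}$$
satisfies both definitions, with $x_0=0$, $t_0=\frac1{2(\mu+2)}$ and $\alpha=i\sqrt{\mu+2}$. This is verified in Appendix B.

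## 3 Deformation of the $g$-function near the catastrophe point

Fix a small $\rho>0$. Let $\mathbb D=\{|z-\alpha|<\rho\}$ and $\mathbb A=\{\rho/2<|z-\alpha|<2\rho\}$, and choose $\zeta_*>0$ with $|\zeta_0|>3\zeta_*$ on $\mathbb A$. For small $\nu,E\in\mathbb C$ and $|\zeta|\ge\zeta_*$ put
$$\lambda(\zeta)=\sqrt{4\zeta^3-2\nu\zeta+2E},\qquad G(\zeta)=\int\lambda\,d\zeta=\tfrac45\zeta^{5/2}-\nu\zeta^{1/2}-E\zeta^{-1/2}+\cdots.\tag{3-1}$$
The series is integrated term by term, and the omitted terms are at least quadratic in $(\nu,E)$.

The Banach algebra of bounded holomorphic functions on $\mathbb A$ splits as $\mathcal B_+\oplus\mathcal B_-$, according to nonnegative and negative powers of $z-\alpha$. For $k\in\mathcal B_-$ let $k^\dagger(z)=\overline{k(\bar z)}$, and define
$$h=h_0+R\,\big[\Delta x+2(z+a)\Delta t+k+k^\dagger\big],\qquad g=\tfrac12\big(h+f(\cdot\,;x,t)\big).\tag{3-2}$$
Outside $\mathbb D$ we still have $h_++h_-=0$ on $\gamma_m$. The function $g$ is still Schwarz symmetric and holomorphic at infinity, and
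$$\Phi:=4g(\infty)=4g_0(\infty)-2a\Delta x+2(b^2-2a^2)\Delta t+4\operatorname{Re}\lim_{z\to\infty}zk(z).$$

**Proposition 3.1.** *For small $(\nu,E)$ there is a unique $(\zeta,k,x,t)\in\mathcal B_+\times\mathcal B_-\times\mathbb R^2$ near $(\zeta_0,0,x_0,t_0)$ such that*
$$ih(z)=G(\zeta(z))\quad\text{on }\mathbb A\setminus\gamma_m.\tag{3-3}$$
*It depends real-analytically on $(\nu,E)$, and*
$$s=-\omega_0\nu+O(|E|+|\nu|^2),\qquad k=O(|E|+|\nu|^2).\tag{3-4}$$

**Proof.** Divide (3-3) by $iR$. The right side becomes $\omega\,(\zeta/\zeta_0)^{1/2}$ times a Laurent series in $\zeta$. We therefore have a real-analytic equation in $\mathcal B_+\oplus\mathcal B_-$, which holds at $\nu=E=0$ by Definition 2.2(b). Its linearization is
$$\Delta x+2(z+a)\Delta t+k+k^\dagger-2\omega\zeta_0\,\delta\zeta=-\omega\,(\nu+E/\zeta_0).\tag{3-5}$$
This system is triangular for any right-hand side:

- The $\mathcal B_-$ component determines $k$, since $k^\dagger\in\mathcal B_+$.
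- The value at $\alpha$ of the $\mathcal B_+$ component then determines $s$, and hence $(\Delta x,\Delta t)$, since $b\ne0$.
- The remainder determines $\delta\zeta$, since $\omega\zeta_0$ has only a simple zero, at $\alpha$.

The implicit function theorem applies. For $E=0$, (3-5) gives $k=0$ and $s=-\omega_0\nu$, which proves (3-4). **Q.E.D.**

We write $(x,t)=\mathcal X(\nu,E)$ and $\Phi=\Phi(\nu,E)$ for this solution. The map $\zeta$ is conformal on $\overline{\mathbb D}$. We let $\alpha_1,\alpha_2,\alpha_3$ be the preimages under $\zeta$ of the roots of $\lambda^2$.

**Lemma 3.1.** *With $(x,t)=\mathcal X(\nu,E)$,*
$$\sum_j\alpha_j=3\alpha+\frac ib\left(\frac{3\Delta t}{d_0}-\frac{d_1s}{2d_0^2}\right)+O(|E|+|\nu|^2).$$

**Proof.** By (3-3), $h'^2=-\lambda^2\zeta'^2$ extends holomorphically to $\mathbb D$, with zeros $\alpha_j$. The argument principle and an integration by parts give
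$$\sum_j(\alpha_j-\alpha)=-\frac1{\pi i}\oint_{\partial\mathbb D}\log\frac{h'}{h_0'}\,dz .$$
Put $u=z-\alpha$. Up to $O(|E|+|\nu|^2)$ we have $h-h_0=R\,(s+2u\Delta t)$, and the logarithm equals
$$\frac{(u+ib)(s+2u\Delta t)+2u(u+2ib)\Delta t}{u^2(u+2ib)^2(d_0+d_1u+\cdots)}.$$
The residue at $u=0$ is $-i(6\Delta t-sd_1/d_0)/(4bd_0)$. **Q.E.D.**

## 4 The Painlevé I linear problem

### 4.1 The *tritronquée* transcendent

Let $y_*$ be the solution of (1-2) with $y_*\sim-\sqrt{v/6}$ in $|\arg v|<4\pi/5$, and put $y(v)=e^{4\pi i/5}y_*(e^{2\pi i/5}v)$. By [CHT], the poles of $y$ lie in the sector $|\arg v-\frac{3\pi}5|\le\frac\pi5$.

Consider the system $\varepsilon\psi_\zeta=\mathcal A\psi$ in two cases:
$$\mathcal A^{\rm reg}=\begin{pmatrix}P&2\zeta^2+2U\zeta+2U^2-\nu\\2(\zeta-U)&-P\end{pmatrix},\qquad\mathcal A^{\rm pole}=\begin{pmatrix}0&1\\\lambda^2&0\end{pmatrix}.\tag{4-1}$$
In the first case $E=\frac12P^2+\nu U-2U^3$. In both cases the eigenvalues are $\pm\lambda$.

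With the values (1-3), $\mathcal A^{\rm reg}$ is the Painlevé I Lax matrix in the variable $\zeta=\varepsilon^{2/5}\xi$, up to a constant diagonal conjugation. With $(\nu,E)=(\nu_p,E_p)$, $\mathcal A^{\rm pole}$ is Masoero's cubic oscillator $\phi''=(4\xi^3-2v_p\xi-28\beta)\phi$. Here $\beta=-H_p/14$ is the coefficient of $(v-v_p)^4$ in $y$.

We use two known facts.

**(F1)** (Kapaev [Ka] for the first system, Masoero [Ma] for the second.) For these parameter values, the solutions recessive along $\arg\zeta=\frac{2\pi}5$ and $\arg\zeta=-\frac{2\pi}5$ are proportional. So are those recessive along $\arg\zeta=0$ and $\arg\zeta=-\frac{4\pi}5$. This is the vanishing of two Stokes multipliers, after the above rotation of $y_*$.

**(F2)** (Steinmetz [St]; see also Shimomura [Sh].) For every solution of (1-2), the functions $\xi\mapsto v^{-1/2}y(v+v^{-1/4}\xi)$, $|v|>1$, form a normal family, and no limit function is identically $\infty$.

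Put $\ell(v)=(1+|v|)^{1/4}$.

**Lemma 4.1.** *For some $c_0>0$ the disks $\Delta_p=\{|v-v_p|<c_0/\ell(v_p)\}$ are disjoint. Let $\mathcal H=H+(v-v_p)^{-1}$ in $\Delta_p$, and $\mathcal H=H$ outside these disks. Then, with derivatives taken piecewise,*
$$|\mathcal H|\le c\,\ell^6,\qquad|\mathcal H'|\le c\,\ell^2,\qquad|\mathcal H''|\le c\,\ell^3 .$$

**Proof.** As $v\to\infty$, every limit function in (F2) solves $Y''=6Y^2-1$, so its poles are double. By Hurwitz's theorem, two poles of $y$ cannot approach each other on the scale $1/\ell$. Likewise, $y/\ell^2$ can tend to infinity only if the distance to a pole tends to zero on this scale.

Hence for small $c_0$ the disks of doubled radius are disjoint, and $|y|\le c\ell^2$ outside the disks of halved radius. Cauchy's estimate gives $|y'|\le c\ell^3$ outside the $\Delta_p$, and then $|H|\le c\ell^6$ there. The maximum principle gives the bounds inside each $\Delta_p$. **Q.E.D.**

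### 4.2 The map $(x,t)\mapsto v$

Fix a smooth cutoff $\chi$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. For $|\nu|\le\delta$ put
$$\widetilde H(v)=H(v)+\sum_{|\nu_p|\le2\delta}\chi\!\left(\frac{|v-v_p|}{L\varepsilon^{1/5}}\right)\frac1{v-v_p},\qquad\widetilde E=\varepsilon^{6/5}\widetilde H.$$
From now on we first choose $L$ large, then $\delta$ small, and then $\varepsilon$ small.

**Proposition 4.1.** *The map $\nu\mapsto\mathcal X(\nu,\widetilde E)$ is a smooth embedding of $\{|\nu|\le\delta\}$ and sends $\nu_p$ to $(x_p,t_p)$. Its image contains $D=\{|s|<|\omega_0|\delta/5\}$. The inverse map $v(x,t,\varepsilon)$ satisfies*
$$\varepsilon^{4/5}v=-s/\omega_0+O(\varepsilon+|s|^{3/2}).\tag{4-2}$$
*Every point of $D$ is of one of two kinds.*

- ***Regular:*** *$|v-v_p|\ge L\varepsilon^{1/5}$ for all poles. Then $(x,t)=\mathcal X(\nu,E)$ and $|U|+|P|=O(L^{-2}+\delta^{1/2})$.*
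- ***Near a spike:*** *$|v-v_p|<L\varepsilon^{1/5}$ for a pole with $|\nu_p|<\delta$. Then $(x,t)$ is within $L'\varepsilon$ of $(x_p,t_p)$, where $L'$ does not depend on $\delta$, $\varepsilon$ or $p$.*

**Proof.** We have $\varepsilon^{1/5}\ell=(\varepsilon^{4/5}+|\nu|)^{1/4}=O(\delta^{1/4})$, so each cutoff is supported in its own $\Delta_p$. There
$$\widetilde H=\mathcal H-(1-\chi)(v-v_p)^{-1}.$$
Thus $\widetilde H$ is smooth and $\widetilde H(v_p)=H_p$. Lemma 4.1 gives
$$|\widetilde E|\le c\,(\varepsilon+|\nu|^{3/2}),\qquad|\nabla_\nu\widetilde E|\le c\,(\delta^{1/2}+L^{-2}).\tag{4-3}$$

By (3-4), the differential of $\nu\mapsto s$ is then within $|\omega_0|/2$ of multiplication by $-\omega_0$. The map is therefore bi-Lipschitz on the disk. The image of $|\nu|\le\delta/2$ contains the disk of radius $|\omega_0|\delta/4$ about $s|_{\nu=0}=O(\varepsilon)$, and so contains $D$.

Formula (4-2) follows from (3-4) and (4-3). At regular points $\widetilde H=H$, and the bounds on $U$ and $P$ follow from Lemma 4.1. The last assertion is the Lipschitz bound. **Q.E.D.**

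### 4.3 The local solution

Let $F=\frac1{\sqrt{2i}}\begin{pmatrix}i&1\\-i&1\end{pmatrix}$, so that $\det F=1$ and $\sigma_3F=F\sigma_2$. For small parameters and $|\zeta|\ge\zeta_*$ put
$$V^{\rm reg}=\begin{pmatrix}1&\frac P{2(\zeta-U)}\\0&1\end{pmatrix}m^{\sigma_3/2}Fe^{-\kappa\sigma_3},\qquad V^{\rm pole}=\lambda^{-\sigma_3/2}F,\tag{4-4}$$
where
$$m=\frac{\lambda}{2(\zeta-U)},\qquad\kappa=\int_\infty^\zeta\frac{P\,d\zeta}{2\lambda(\zeta-U)} .$$
These matrices do not involve $\varepsilon$. In both cases, direct computation gives
$$\det V=1,\qquad\mathcal AV=-\lambda V\sigma_3,\qquad V(e^{2\pi i}\zeta)=V(\zeta)\,i\sigma_2.\tag{4-5}$$

**Lemma 4.2.** *Suppose the parameters in (4-1) come from the tritronquée, as in (F1), and lie in a fixed small neighborhood of $0$. Then $\varepsilon\Psi_\zeta=\mathcal A\Psi$ has an entire solution with $\det\Psi=1$ such that, uniformly on $\partial\mathbb D$ and in the parameters,*
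$$\Psi(\zeta(z))\,K(z)\,e^{ih(z)\sigma_3/\varepsilon}=V(\zeta(z))+O(\varepsilon).$$

The proof is in Appendix A.

## 5 Uniform approximation of the NLS solution

### 5.1 The model problem

Let $\theta=Xz+2Tz^2$ with $X,T$ real, and let $V$ be either of the matrices (4-4).

**Problem 5.1.** Find a locally bounded matrix $N(z)$, holomorphic off $\overline{\mathbb D}\cup\gamma_m$ and its mirror image, such that:

1. $N_+=N_-\,i\sigma_2$ on $\gamma_m\cup\bar\gamma_m$, oriented upward;
2. $N(z)V(\zeta(z))^{-1}$ extends holomorphically into $\mathbb D$, and $N(z)V(\zeta(\bar z))^*$ extends holomorphically into the mirror disk;
3. $M:=Ne^{i\theta\sigma_3}=\mathbf 1+M_1/z+M_2/z^2+\cdots$ at infinity.

Set $Q=-2(M_1)_{12}$. In the two cases we write $Q^{\rm reg}(X,T;U,P,\nu)$ and $Q^{\rm pole}(X,T;\nu,E)$.

**Lemma 5.1.** *For all $X,T$ and all small parameters, Problem 5.1 has a unique solution. It is real-analytic in $X$, $T$ and the parameters, and it satisfies $\det N=1$ and $N(z)N(\bar z)^*=\mathbf 1$. The function $Q$ is a possibly degenerate two-phase NLS solution with branch-points $\alpha_j,\bar\alpha_j$. Moreover*
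$$Q^{\rm reg}(-X,-T;U,-P,\nu)=\overline{Q^{\rm reg}(X,T;U,P,\nu)},\qquad Q^{\rm pole}(-X,-T)=\overline{Q^{\rm pole}(X,T)}.\tag{5-1}$$

**Proof.** Put
$$\mathfrak p=\frac{z-\alpha}{z-\bar\alpha},\qquad\Theta=R\,\big(X+2(z+a)T\big),\qquad\phi_0=-2aX+2(b^2-2a^2)T.$$
The plane wave matrix $N_0=e^{i\phi_0\sigma_3/2}\,\mathfrak p^{\sigma_2/4}e^{-i\Theta\sigma_3}$ satisfies conditions 1 and 3.

Define $\mathcal N=NN_0^{-1}$ outside the disks, and let $\mathcal N$ be the extensions in condition 2 inside them. This gives an RHP on two circles, normalized to $\mathbf 1$ at infinity. The jumps are $\mathcal J=N_0V^{-1}$ on $\partial\mathbb D$ and $(\mathcal J(\bar z)^*)^{-1}$ on its mirror image. By (4-5) they are single-valued, analytic and unimodular, so the associated singular integral operator is Fredholm of index zero.

We apply Zhou's vanishing argument [Zh]. If $\mathcal N=O(1/z)$ solves the homogeneous problem, then $\mathcal N(z)\mathcal N(\bar z)^*$ has no jump in $\mathbb C_+$ and is $O(z^{-2})$. Hence $\int_{\mathbb R}\mathcal N\mathcal N^*dz=0$, and $\mathcal N=0$. The operator is therefore invertible. It depends real-analytically on all the parameters, and so does its inverse. Liouville's theorem gives $\det N=1$, and uniqueness gives the symmetry of $N$.

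The matrices $N_XN^{-1}$ and $N_TN^{-1}$ are entire, hence polynomial. They form the NLS Lax pair, by the usual dressing argument. By (4-5), the matrix
$$\Big(\prod_j(z-\alpha_j)(z-\bar\alpha_j)\Big)^{1/2}N\sigma_3N^{-1}$$
is also entire, and so is a cubic polynomial. This is the two-phase property.

Finally, $V\mapsto\sigma_3V\sigma_2$ changes $P$ to $-P$ in $V^{\rm reg}$ and fixes $V^{\rm pole}$. Thus $\sigma_2N\sigma_2$ solves the problem with $X,T,P$ negated. Together with $M_1^*=-M_1$, this gives (5-1). **Q.E.D.**

Some values of $Q$ are elementary. Let $\mathfrak p_j=(z-\alpha_j)/(z-\bar\alpha_j)$. If $N=\big(\prod\mathfrak p_j^{n_j}\big)^{\sigma_2/4}$ at $X=T=0$, then
$$Q(0,0)=\sum_j n_j\operatorname{Im}\alpha_j,\qquad Q_X(0,0)=-i\sum_j n_j\operatorname{Im}(\alpha_j^2).\tag{5-2}$$
This follows by expanding at infinity and using the $X$-equation, which gives $\partial_X(M_1)_{12}=-2i(M_2)_{12}+2i(M_1)_{12}(M_1)_{22}$.

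### 5.2 The error estimate

**Theorem 5.1.** *Let $r_0$ and $(x_0,t_0)$ satisfy Definitions 2.1 and 2.2. Let the parameters be as in Lemma 4.2, in either case, and let $(x,t)=\mathcal X(\nu,E)$. Then*
$$q(x+\varepsilon X,t+\varepsilon T,\varepsilon)=e^{i\Phi(\nu,E)/\varepsilon}Q(X,T)+O(\varepsilon),$$
*uniformly in the parameters and for bounded $X,T$. The same holds for any fixed derivative in $X,T$.*

**Proof.** *Step 1: the error matrix.* Fix $\Lambda$ so large that all the contours lie in $|z|<\Lambda$, and replace $S$ by $1$ in $|z|>\Lambda$. With $f=f(\cdot\,;x,t)$, define in $\mathbb C_+$
$$\Xi=e^{-i\Phi\sigma_3/(2\varepsilon)}\,\Gamma(z;x+\varepsilon X,t+\varepsilon T)\,e^{-i\theta\sigma_3}S^{-\sigma_3/2}e^{if\sigma_3/\varepsilon},$$
$$\mathcal E=\begin{cases}\Xi\,K\,e^{ih\sigma_3/\varepsilon}N^{-1}&\text{outside }\mathbb D,\\ \Xi\,\Psi(\zeta)^{-1}\,(NV^{-1})^{-1}&\text{in }\mathbb D.\end{cases}$$
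In $\mathbb C_-$ set $\mathcal E(z)=(\mathcal E(\bar z)^*)^{-1}$.

The matrix $\mathcal E$ is holomorphic in $\mathbb D$ and has no jump on $\gamma_m$. For large $z$ it equals
$$e^{-i\Phi\sigma_3/(2\varepsilon)}\,\Gamma\,e^{2ig\sigma_3/\varepsilon}M^{-1}.$$
Thus $\mathcal E=\mathbf 1+\mathcal E_1/z+o(1/z)$, and
$$q=e^{i\Phi/\varepsilon}\big(Q-2(\mathcal E_1)_{12}\big).\tag{5-3}$$
Every jump of $\mathcal E$ has the form $J=NJ_0N^{-1}$, with $J_0$ independent of $X,T$. By Lemma 5.1 and compactness, $N^{\pm1}$ are uniformly bounded on the contour.

*Step 2: jumps off the real axis.* On $\partial\mathbb D$, Lemma 4.2 gives $J_0=\mathbf 1+O(\varepsilon)$. On $|z|=\Lambda$ the same follows from Definition 2.1(b).

On $\gamma_c$ the matrix $J_0$ is triangular with off-diagonal entry $\pm e^{2ih/\varepsilon}$, and on $\gamma_l,\gamma_r$ with entry $\pm e^{-2ih/\varepsilon}$. Outside $\mathbb D$ these entries are exponentially small, because the inequalities in Definition 2.2(c) are strict and $h-h_0$ is small.

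*Step 3: the jump on the real axis.* Multiplying out the factors gives $J_0=\mathbf B^*\mathbf B$, where $r=r(z;x,t)$ and
$$\mathbf B=\begin{pmatrix}1&0\\r-j_1Se^{-2if/\varepsilon}&1\end{pmatrix}S^{-\sigma_3/2}e^{2ig\sigma_3/\varepsilon}\begin{pmatrix}1&j_2e^{-2ih/\varepsilon}\\0&1\end{pmatrix}.$$
Here $j_1=1_{(\mu_c,\mu_+)}$, and $j_2$ is supported on $[\mu_l,\mu_r]$.

Since $g$ is real on $\mathbb R$, we have $|e^{-2ih/\varepsilon}|=e^{-2|w|/\varepsilon}$ on $[\mu_l,\mu_r]$. Also $|e^{-2if/\varepsilon}|=e^{-2|w|/\varepsilon}$ on $[\mu_c,\mu_-]$. By Definition 2.1, both off-diagonal entries are therefore negligible, and so is $|S|-1$.

Hence $\mathbf B^{\pm1}$ are bounded and $J_0-\mathbf 1$ is negligible. As $N$ is unitary on $\mathbb R$, **the jump $J$ is Hermitian there, and $J\ge c\mathbf 1$.**

*Step 4: inversion.* Let $\mathcal C_\pm$ be the Cauchy boundary operators, and let $\mathcal T\varphi=\varphi-\mathcal C_-\big(\varphi(J-\mathbf 1)\big)$ on $L^2$ of the contour.

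First replace the jumps of Step 2 by $\mathbf 1$. This changes $\mathcal T$ by $O(\varepsilon)$ in norm. The resulting operator is block triangular, and its diagonal blocks are the identity and
$$\mathcal T_0\varphi=\Pi_+\varphi+\Pi_-(\varphi J)\quad\text{on }L^2(\mathbb R).$$
Here $\Pi_\pm=\pm\mathcal C_\pm$ are complementary orthogonal projections.

The equation $\mathcal T_0\varphi=\psi$ means
$$\Pi_+\varphi=\Pi_+\psi,\qquad \Pi_-\big((\Pi_-\varphi)J\big)=\Pi_-\psi-\Pi_-\big((\Pi_+\psi)J\big).$$
By Step 3, the operator on the left of the second equation is self-adjoint and at least $c$ on the range of $\Pi_-$. Hence $\mathcal T_0^{-1}$, and with it $\mathcal T^{-1}$, is uniformly bounded.

*Step 5: conclusion.* Steps 2 and 3 give $\|J-\mathbf 1\|_{L^1}=O(\varepsilon)$ and $\|J-\mathbf 1\|_{L^2}=O(\varepsilon^{1/2})$. The function $\varphi=\mathcal E_--\mathbf 1$ solves $\mathcal T\varphi=\mathcal C_-(J-\mathbf 1)$, so $\|\varphi\|_{L^2}=O(\varepsilon^{1/2})$. Therefore
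$$\mathcal E_1=-\frac1{2\pi i}\int(\mathbf 1+\varphi)(J-\mathbf 1)\,dz=O(\varepsilon),$$
and (5-3) gives the claim.

The derivatives of $N^{\pm1}$ in $X,T$ grow at most polynomially in $z$. So the derivatives of $J-\mathbf 1$ obey the same $L^1$, $L^2$ and $L^\infty$ bounds. Differentiating the equation for $\varphi$ gives the estimate for derivatives. **Q.E.D.**

### 5.3 Behavior away from the spikes

**Theorem 5.2.** *Uniformly over the regular points of $D$, with $v=v(x,t,\varepsilon)$ in (1-3),*
$$q(x,t,\varepsilon)=e^{i\Phi(\nu,E)/\varepsilon}Q^{\rm reg}(0,0;U,P,\nu)+O(\varepsilon).$$

**Proof.** By Proposition 4.1, the parameters are small and $(x,t)=\mathcal X(\nu,E)$. Apply Theorem 5.1. **Q.E.D.**

**Corollary 5.1.** *At the regular points of $D$,*
$$-\frac\varepsilon2\,\partial_x\arg q+i|q|=\alpha-\frac{2\varepsilon^{2/5}}{C}\,y(v)+O\big(|U|^2+|P|^2+|\nu|+\varepsilon\big).\tag{5-4}$$
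*If $v_{\rm lin}=-\varepsilon^{-4/5}s/\omega_0$ stays in a compact set free of poles, then (5-4) holds with $v_{\rm lin}$ in place of $v$ and with remainder $O(\varepsilon^{4/5})$.*

**Proof.** First let $P=\nu=0$. Then $\lambda^2=4(\zeta^3-U^3)$, with roots $e_1,e_2$ and $e_3=U$, and $e_1+e_2=-U$. Also
$$V^{\rm reg}=Fm^{\sigma_2/2},\qquad m^2=\frac{(\zeta-e_1)(\zeta-e_2)}{\zeta-e_3}.$$
So $N=(\mathfrak p_1\mathfrak p_2/\mathfrak p_3)^{\sigma_2/4}$ at $X=T=0$.

Since $\alpha_j=\alpha+e_j/C+O(U^2)$, we have
$$\alpha_1^n+\alpha_2^n-\alpha_3^n=(\alpha-2U/C)^n+O(U^2),\qquad n=1,2.$$
By (5-2), the quantity $-\frac12\partial_X\arg Q^{\rm reg}+i|Q^{\rm reg}|$ at $X=T=0$ equals $\alpha-2U/C+O(U^2)$.

This quantity is real-analytic in $(U,P,\nu)$, and by (5-1) it is **even in $P$**. Restoring $P$ and $\nu$ therefore changes it by $O(|P|^2+|\nu|)$. Theorem 5.1, with one derivative, now gives (5-4).

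For the last assertion, (4-2) gives $v=v_{\rm lin}+O(\varepsilon^{1/5})$, so $v$ stays away from the poles. Then $E=O(\varepsilon^{6/5})$, and (3-4) improves the estimate to $v=v_{\rm lin}+O(\varepsilon^{2/5})$. **Q.E.D.**

**Remark 5.1.** Equivalently, on such compact sets,
$$|q|^2+ib\,\varepsilon\partial_x\arg q=b^2-2iab+\frac{4ib}{C}\,\varepsilon^{2/5}y(v_{\rm lin})+O(\varepsilon^{4/5}).$$
This is the form in which [BT] state the conjecture of [DGK], now with the conjectured remainder.

## 6 Approximation near the poles of the *tritronquée*

### 6.1 The rational breather

Let $\varsigma=2b\,\big(X+2(\alpha+a)T\big)$. The Peregrine breather is
$$Q_{br}(X,T)=b\,e^{i\phi_0}\left(1-4\,\frac{1+i\operatorname{Im}\varsigma}{1+|\varsigma|^2}\right).$$

**Lemma 6.1.** *We have $Q^{\rm pole}(0,0;\nu,E)=-\sum_j\operatorname{Im}\alpha_j$ and $Q^{\rm pole}(X,T;0,0)=Q_{br}(X,T)$.*

**Proof.** Since $V^{\rm pole}=F\lambda^{-\sigma_2/2}$, the solution at $X=T=0$ is $N=(\mathfrak p_1\mathfrak p_2\mathfrak p_3)^{-\sigma_2/4}$. The first formula follows from (5-2).

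The second is a Darboux transformation at the branch-point, as in [BT, BM]. Let $e_\pm=(1,\pm i)^T$. The matrix $W=\mathfrak p^{\sigma_2/4}e^{-i\Theta\sigma_3}\mathfrak p^{-\sigma_2/4}$ is entire, because
$$We_-=\cos\Theta\,e_--i(z-\alpha)\frac{\sin\Theta}Re_+,\qquad We_+=\cos\Theta\,e_+-i(z-\bar\alpha)\frac{\sin\Theta}Re_-.$$
We look for $N$ in the form
$$N=e^{i\phi_0\sigma_3/2}\,\mathcal DW\,\mathfrak p^{\sigma_2/4},\qquad\mathcal D=\mathbf 1+\frac{A_1}{z-\alpha}+\frac{A_2}{z-\bar\alpha}.$$
For $\nu=E=0$, condition 2 of Problem 5.1 says that $\mathcal DW\mathfrak p^{\sigma_2}$ is holomorphic at $\alpha$ and $\bar\alpha$. This amounts to
$$A_1e_-=A_2e_+=0,\qquad A_2e_-=-2ibe_--\varsigma A_1e_+,\qquad A_1e_+=2ibe_++\bar\varsigma A_2e_-.$$
The solution is
$$A_1e_+=2ib\,\frac{e_+-\bar\varsigma e_-}{1+|\varsigma|^2},\qquad A_2e_-=-2ib\,\frac{e_-+\varsigma e_+}{1+|\varsigma|^2}.$$
Hence $Q=e^{i\phi_0}\big(b-2(A_1+A_2)_{12}\big)=Q_{br}$. **Q.E.D.**

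### 6.2 Shape, position and height of the spikes

**Theorem 6.1.** *Let $r_0$ and $(x_0,t_0)$ satisfy Definitions 2.1 and 2.2. The following hold uniformly over all poles with $|v_p|\le\delta\varepsilon^{-4/5}$. We write $\Phi_p=\Phi(\nu_p,E_p)$.*

*(i) For $X^2+T^2\le L'^2$,*
$$q(x_p+\varepsilon X,t_p+\varepsilon T,\varepsilon)=e^{i\Phi_p/\varepsilon}Q^{\rm pole}(X,T;\nu_p,E_p)+O(\varepsilon)\tag{6-1}$$
*and*
$$q(x_p+\varepsilon X,t_p+\varepsilon T,\varepsilon)=e^{i\Phi_p/\varepsilon}Q_{br}(X,T)+O(\varepsilon^{4/5}+|s_p|).\tag{6-2}$$

*(ii) In this disk $|q|$ has exactly one local maximum higher than $2b$. It lies within $O(\varepsilon^2)$ of $(x_p,t_p)$. Its height is*
$$\sum_j\operatorname{Im}\alpha_j(\nu_p,E_p)+O(\varepsilon)=3b+\frac1b\operatorname{Re}\left(\frac{3(t_p-t_0)}{d_0}-\frac{d_1s_p}{2d_0^2}\right)+O(\varepsilon+|s_p|^{3/2}).\tag{6-3}$$

*(iii) Different poles give different maxima. Every local maximum of $|q|$ in $D$ that is higher than $2b$ is one of these.*

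**Proof.** Lemma 4.1 and (4-2) give
$$|E_p|\le c\,(\varepsilon^{4/5}+|\nu_p|)^{3/2},\qquad|\nu_p|\le c\,(\varepsilon+|s_p|).$$
So the parameters are small, and Theorem 5.1 gives (6-1). Formula (6-2) follows from Lemma 6.1 and the real-analyticity of $Q^{\rm pole}$ in $(\nu,E)$. Both formulas hold in $C^2$ with respect to $(X,T)$.

For (ii), note that
$$\frac{|Q_{br}|^2}{b^2}=1+8\,\frac{1+(\operatorname{Im}\varsigma)^2-(\operatorname{Re}\varsigma)^2}{(1+|\varsigma|^2)^2}.$$
Where $|Q_{br}|>b$, the derivative in $\operatorname{Re}\varsigma$ vanishes only on $\operatorname{Re}\varsigma=0$. On that line the fraction equals $1/(1+(\operatorname{Im}\varsigma)^2)$. So the only critical point with $|Q_{br}|>b$ is the origin, which is a nondegenerate maximum.

For small $\delta$ and $\varepsilon$, (6-2) then shows that $|q|^2$ has exactly one critical point with $|q|>2b$ in the disk. It is a maximum, it is near the origin, and the Hessian there is uniformly nondegenerate.

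By (5-1), $|Q^{\rm pole}|^2$ is even in $(X,T)$. Hence (6-1) shows that the $(X,T)$-gradient of $|q|^2$ at the origin is $O(\varepsilon)$. The maximum is thus at $(X,T)=O(\varepsilon)$, which is a distance $O(\varepsilon^2)$ in $(x,t)$. Its height follows from Lemmas 6.1 and 3.1.

For (iii), Lemma 4.1 and the bi-Lipschitz bound show that the points $(x_p,t_p)$ are at least $c\varepsilon$ apart. At regular points $|q|<2b$, by (5-4). By Proposition 4.1, all other points of $D$ lie in the disks just considered. **Q.E.D.**

For a fixed pole, (3-4) gives $s_p=-\omega_0\varepsilon^{4/5}v_p+O(\varepsilon^{6/5})$. The error in the Peregrine shape and in the height $3b$ is then $O(\varepsilon^{4/5})$, compared with $O(\varepsilon^{1/5})$ in [BT]. The next example shows that the exponent $4/5$ cannot be improved.

**Example 6.1.** Take the data (2-3) and put $B=1+\mu/2$. Appendix B gives
$$d_0=-\frac1{3B^3},\qquad d_1=-\frac{2ib}{5B^5},\qquad\omega_0=(12bB^3)^{-1/5}e^{9\pi i/10}.$$
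By (6-3), the spike heights are
$$3\sqrt{\mu+2}-\tfrac9{40}(\mu+2)^{3/2}(5\mu+18)\,(t_p-t_0)+O(\varepsilon+|s_p|^{3/2}).\tag{6-4}$$
For each fixed pole, $t_p-t_0$ is positive and of exact order $\varepsilon^{4/5}$, by the sector of [CHT]. So these spikes are lower than $3b$ by an amount of that order.

**Remark 6.1.** The case $\mu=0$ has solitons and is not covered by our proof, but it allows a comparison with published numbers. For $\varepsilon=1/33$, [BT] give $t_p-t_0\approx0.0291$ and report a computed first peak of height $3.9256$. The first two terms of (6-4) give $3.91$, whereas $3b\approx4.24$.

## Appendix A. Estimate of the local solution on a fixed circle

We prove Lemma 4.2. In the pole case write $\psi=(\phi,\varepsilon\phi')^T$, so that $\varepsilon^2\phi''=\lambda^2\phi$, and set $\kappa=0$. In the regular case write
$$\psi^{(2)}=\sqrt{2(\zeta-U)}\,\phi,\qquad\psi^{(1)}=\frac{\varepsilon\,\partial_\zeta\psi^{(2)}+P\psi^{(2)}}{2(\zeta-U)}.$$
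The system then becomes
$$\varepsilon^2\phi''=\left(\lambda^2+\frac{\varepsilon P}{\zeta-U}+\frac{3\varepsilon^2}{4(\zeta-U)^2}\right)\phi .$$

**WKB estimate.** Let $\tilde\lambda=\lambda+\varepsilon\kappa'$. In both cases the potential is $\tilde\lambda^2+O(\varepsilon^2\zeta^{-2})$ on $|\zeta|\ge\zeta_*$. The Liouville transformation $u=G/\varepsilon+\kappa$, $\phi=\tilde\lambda^{-1/2}\varphi$ gives
$$\varphi_{uu}=(1+\varrho)\varphi,\qquad\varrho=O(\varepsilon^2\zeta^{-5})=O(u^{-2}).$$
The ratio of $\varepsilon u$ to $\frac45\zeta^{5/2}$ is uniformly close to $1$.

Fix an even $n$ and consider the region
$$|\zeta|\ge2\zeta_*,\qquad\left|\arg\zeta-\tfrac{2\pi n}5\right|\le\tfrac{2\pi}5+\tfrac\pi{50}.\tag{A.1}$$
Measure $\arg u$ from the direction corresponding to the central ray. Then $|\arg u|\le13\pi/12$ in this region. Put $\varphi=e^{-u}\eta$ and solve
$$\eta(u)=1+\frac12\int_u^\infty\big(1-e^{2(u-u')}\big)\varrho(u')\eta(u')\,du'.$$
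The path is the ray of direction $e^{\pm i\pi/4}$, with the sign of $\arg u$.

This ray stays at distance at least $|u|/2$ from the origin, so it remains in the image of $|\zeta|>\zeta_*$. Along it $\operatorname{Re}u'$ increases, and $\int|\varrho|\,|du'|=O(1/|u|)$. Iteration gives $\eta=1+O(1/u)$ and $\eta_u=O(1/u)$. The two choices of direction give the same recessive solution. For odd $n$, replace $u$ by $-u$.

Let $V_1,V_2$ be the columns of $V$. Returning to $\psi$, we obtain entire solutions $\psi_n$, recessive along $\arg\zeta=2\pi n/5$, such that in (A.1)
$$\psi_n=\begin{cases}V_1e^{-G/\varepsilon},&n\text{ even},\\V_2e^{G/\varepsilon},&n\text{ odd},\end{cases}\tag{A.2}$$
with relative error $O(\varepsilon|\zeta|^{-5/2})$ in each component.

**Connection formulas.** By (4-5) and $G(e^{2\pi i}\zeta)=-G(\zeta)$, we have $\psi_{n+5}=(-1)^n\psi_n$. The solutions that (F1) declares proportional have the same asymptotics on a common ray, so they are equal. Hence
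$$\psi_{-1}=\psi_1,\qquad\psi_3=\psi_{-2}=\psi_0,\qquad\psi_{-3}=-\psi_2 .$$
Determinants of solutions are constant. Letting $\zeta\to\infty$ in (A.2) gives
$$\det(\psi_0,\psi_1)=\det(\psi_2,\psi_1)=\det(\psi_2,\psi_3)=1.$$
It follows that $\psi_2=\psi_0-\psi_1$.

Take $\Psi=(\psi_0,\psi_1)$. By (2-2), $\Psi K$ has the following columns.

| $\arg\zeta_0$ | $[-\pi,-\frac{4\pi}5]$ | $[-\frac{4\pi}5,\frac{2\pi}5]$ | $[\frac{2\pi}5,\frac{4\pi}5]$ | $[\frac{4\pi}5,\pi]$ |
|---|---|---|---|---|
| $\Psi K$ | $(\psi_{-2},\psi_{-3})$ | $(\psi_0,\psi_1)=(\psi_{-2},\psi_{-1})$ | $(\psi_2,\psi_1)$ | $(\psi_2,\psi_3)$ |

Since $\zeta$ is close to $\zeta_0$, at every point of $\partial\mathbb D$ each column equals some $\psi_n$ of the correct parity whose region (A.1) contains $\zeta(z)$. Now (A.2) and $ih=G$ prove the lemma. **Q.E.D.**

## Appendix B. Verification of Example 2.1

Let $\tau=\sqrt{\mu^2/4-1}$, $B=1+\mu/2$, $b=\sqrt{2B}$ and $\mu_\pm=\pm\mu/2$. By [TV] (see also [TVZ1]), the data (2-3) have no solitons. Up to a unimodular constant, their reflection coefficient is given in terms of Euler's function by
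$$r_0=\frac{\varepsilon\,\Gamma\!\big(\frac12+\frac{i(z-\mu_+)}\varepsilon\big)\,\Gamma\!\big(\frac12-\frac{i(z-\tau)}\varepsilon\big)\,\Gamma\!\big(\frac12-\frac{i(z+\tau)}\varepsilon\big)}{\Gamma\!\big(-\frac{i(\mu_++\tau)}\varepsilon\big)\,\Gamma\!\big(-\frac{i(\mu_+-\tau)}\varepsilon\big)\,\Gamma\!\big(\frac12-\frac{i(z-\mu_+)}\varepsilon\big)}.$$

**Definition 2.1.** Write $\Gamma(\frac12+u)=\sqrt{2\pi}\,u^ue^{-u}\mathcal S(u)$. Then $\log\mathcal S=O(1/(1+|u|))$ for $\operatorname{Re}u\ge0$, and $|\mathcal S|^{-2}=1+e^{-2\pi|u|}$ for imaginary $u$. Apply the reflection formula to the first factor of $r_0$. Up to a unimodular constant, the result is
$$r_0=\frac{Se^{-2if_0/\varepsilon}}{1+e^{2\pi(z-\mu_+)/\varepsilon}},\qquad S=c_\varepsilon\,\frac{\mathcal S\big(\frac{z-\tau}{i\varepsilon}\big)\,\mathcal S\big(\frac{z+\tau}{i\varepsilon}\big)}{\mathcal S\big(\frac{z-\mu_+}{i\varepsilon}\big)^2},$$
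where $c_\varepsilon=1+O(e^{-c/\varepsilon})$ is a constant and
$$f_0=\tfrac12\sum_\pm(z\pm\tau)\log(z\pm\tau)-(z-\mu_+)\Big(\log(z-\mu_+)-\frac{i\pi}2\Big).$$
Thus $w=\frac\pi2\big(\mu_+-\max(|z|,\tau)\big)$, and conditions (a) and (b) hold. The difference in (c) is $O(e^{-\pi(\mu_+-z)/\varepsilon})$ on $[\mu_-,\mu_+]$ and $O(e^{2w/\varepsilon})$ outside it, so it is negligible.

**Definition 2.2.** Take $\alpha=ib$, $x_0=0$ and $4t_0=1/B$. Let $\tilde R=\sqrt{z^2+b^2}$ be positive on $\mathbb R$ and cut along $[\alpha,i\infty)$. Define
$$\tilde h(z)=\int_\alpha^z\Big(\frac{\tilde R}B-\operatorname{artanh}\frac{\tilde R}B\Big)dz .$$
Since $B^2-b^2=\tau^2$, we have $\operatorname{Im}\tilde h'=w'$ on $\mathbb R$. Moreover
$$\operatorname{Im}\tilde h(0)=\frac\pi2(B-\tau)-\frac{\pi b^2}{4B}=w(0).$$
So $\operatorname{Im}\tilde h=w$ on $\mathbb R$. On the imaginary axis, $\operatorname{Im}\tilde h$ is positive below $\alpha$ and zero above it.

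Near $\alpha$, $\operatorname{Im}\tilde h$ is negative in a sector about $\arg(z-\alpha)=-\pi/10$. In the first quadrant, $\tilde h=z^2/(2B)+O(1+|z|)$, so $\operatorname{Im}\tilde h\ge-c(1+|z|)$. By the Phragmén–Lindelöf principle, the component of $\{\operatorname{Im}\tilde h<0\}$ containing this sector must reach $(\mu_+,\infty)$.

Choose $\gamma_r$ in this component. Let $\gamma_c$ be its reflection in the imaginary axis, let $\gamma_l=[0,\alpha]$, and let $\gamma_m$ run between $\gamma_l$ and $\gamma_r$. Define $h_0$ by the same integral with $R$ in place of $\tilde R$. Then $h_0=\tilde h$ to the right of $\gamma_m\cup[\alpha,i\infty)$ and $h_0=-\tilde h$ to the left. This gives the signs in (c).

The function $g_0=\frac12(h_0+f)$ is real on $\mathbb R$. At infinity $2g_0'=(1-B+\mu/2)/z+O(z^{-2})=O(z^{-2})$, so (a) holds. Finally,
$$h_0'=-\frac{R^3}{3B^3}-\frac{R^5}{5B^5}-\cdots .$$
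This gives (b), with $\arg C=13\pi/10$, and the values of $d_0,d_1$ in Example 6.1. Comparing with $ih_0'=2\zeta_0^{3/2}\zeta_0'$ gives $d_0=4ib\,\omega_0^5$. Together with $\omega_0^2=iC/(2b)$, this yields the stated $\omega_0$.

## References

[BG] M. Bertola, P. Giavedoni, A degeneration of two-phase solutions of focusing NLS via Riemann–Hilbert problems, arXiv:1412.2273.

[BJM] R. Buckingham, R. Jenkins, P. Miller, Suleimanov–Talanov self-focusing and the hierarchy of the focusing nonlinear Schrödinger equation, arXiv:2507.01393.

[BM] D. Bilman, P. Miller, A robust inverse scattering transform for the focusing nonlinear Schrödinger equation, *Comm. Pure Appl. Math.* 72 (2019).

[BT] M. Bertola, A. Tovbis, Universality for the focusing nonlinear Schrödinger equation at the gradient catastrophe point: rational breathers and poles of the tritronquée solution to Painlevé I, *Comm. Pure Appl. Math.* 66 (2013), 678–752.

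[BT1] M. Bertola, A. Tovbis, Universality in the profile of the semiclassical limit solutions to the focusing nonlinear Schrödinger equation at the first breaking curve, *Int. Math. Res. Not.* (2010).

[BT2] M. Bertola, A. Tovbis, Maximal amplitudes of finite-gap solutions for the focusing nonlinear Schrödinger equation, *Comm. Math. Phys.* 354 (2017).

[CHT] O. Costin, M. Huang, S. Tanveer, Proof of the Dubrovin conjecture and analysis of the tritronquée solutions of $P_I$, *Duke Math. J.* 163 (2014).

[DGK] B. Dubrovin, T. Grava, C. Klein, On universality of critical behavior in the focusing nonlinear Schrödinger equation, elliptic umbilic catastrophe and the tritronquée solution to the Painlevé-I equation, *J. Nonlinear Sci.* 19 (2009), 57–94.

[DK] M. Duits, A. Kuijlaars, Painlevé I asymptotics for orthogonal polynomials with respect to a varying quartic weight, *Nonlinearity* 19 (2006).

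[Ka] A. Kapaev, Quasi-linear Stokes phenomenon for the Painlevé first equation, *J. Phys. A* 37 (2004).

[KMM] S. Kamvissis, K. McLaughlin, P. Miller, *Semiclassical Soliton Ensembles for the Focusing Nonlinear Schrödinger Equation*, Princeton University Press, 2003.

[KT] T. Kawai, Y. Takei, WKB analysis of Painlevé transcendents with a large parameter I, *Adv. Math.* 118 (1996).

[LM] B.-Y. Lu, P. Miller, Universality near the gradient catastrophe point in the semiclassical sine-Gordon equation, *Comm. Pure Appl. Math.* 75 (2022).

[Ma] D. Masoero, Poles of intégrale tritronquée and anharmonic oscillators. A WKB approach, *J. Phys. A* 43 (2010); arXiv:0909.5537, Section 2.

[Sh] S. Shimomura, Growth of the first, the second and the fourth Painlevé transcendents, *Math. Proc. Cambridge Philos. Soc.* 134 (2003).

[St] N. Steinmetz, On Painlevé's equations I, II and IV, *J. Anal. Math.* 82 (2000); A unified approach to the Painlevé transcendents, arXiv:1601.04031.

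[TV] A. Tovbis, S. Venakides, The eigenvalue problem for the focusing nonlinear Schrödinger equation: new solvable cases, *Physica D* 146 (2000).

[TVZ1] A. Tovbis, S. Venakides, X. Zhou, On semiclassical (zero dispersion limit) solutions of the focusing nonlinear Schrödinger equation, *Comm. Pure Appl. Math.* 57 (2004).

[TVZ3] A. Tovbis, S. Venakides, X. Zhou, Semiclassical focusing nonlinear Schrödinger equation I: inverse scattering map and its evolution for radiative initial data, *Int. Math. Res. Not.* (2007).

[Wr] O. Wright, Effective integration of ultra-elliptic solutions of the focusing nonlinear Schrödinger equation, *Physica D* 321–322 (2016).

[Zh] X. Zhou, The Riemann–Hilbert problem and inverse scattering, *SIAM J. Math. Anal.* 20 (1989).
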